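\documentclass{amsart}
\usepackage{mathtools}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Gro}{\widetilde{\operatorname{Gr}}_2}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ph}{ph}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title[Great circle fibrations which are not Hopf]{Great circle fibrations which are not homeomorphic to the Hopf fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every sphere of large enough odd dimension has infinitely many Lipschitz fibrations by great circles, no two of which have homeomorphic bases.
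The rational Pontryagin classes of the base tell them apart, and classify continuous great circle fibrations up to homeomorphism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\begin{quote}
``To prove the conjecture, one must figure out how to capitalize on the hypothesis of \emph{great} sphere fibres.''
Cahn, Gluck and Nuchi \cite{CGN}.
\end{quote}
For \(n\ge 3\), the sphere \(S^{2n+1}\) fibers by circles in infinitely many topologically distinct ways \cite[\S14C]{Wall}.
It has long been expected that when the fibers are great circles, only the Hopf fibration \(S^{2n+1}\to\CP^n\) can occur.

Gluck and Warner \cite{GW} classified the continuous great circle fibrations of \(S^3\), and deformed all of them to Hopf fibrations.
For smooth fibrations in higher dimensions, Sato \cite{Sato} gave an argument for a PL equivalence with the Hopf fibration, and Yang \cite{Yang} for a smooth one.
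Both arguments have been found to be flawed \cite{McKay,McKaySurvey}.
McKay \cite{McKay} proved that a smooth great circle fibration is diffeomorphic to the Hopf fibration if it admits a \emph{hinge}, which is a transversality hypothesis on the embedding of its base into \(\CP^{2n+1}\).
Song \cite{Song} treats the case where that embedding is holomorphic.

We determine what has to replace the hinge, for continuous great circle fibrations and up to homeomorphism.
Such a fibration, with \(n\ge3\), is homeomorphic to the Hopf fibration just when its base has the rational Pontryagin classes of \(\CP^n\) (theorem~\ref{thm:class}).
This is a quick consequence of surgery theory.
Our main result (theorem~\ref{thm:main}) is that the condition can fail: \emph{for every large enough \(n\), infinitely many homeomorphism types of manifolds occur as bases of great circle fibrations of \(S^{2n+1}\).}
The unit vector field tangent to the fibers is Lipschitz in these examples, and is smooth on a dense open set.

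This stops one step short of the smooth conjecture.
We do not obtain a \(C^1\) vector field, and we do not decide whether every smooth great circle fibration is homeomorphic to the Hopf fibration.
We also give no estimate of how large \(n\) has to be.

Several ideas are borrowed.
To straighten orbits, we approximate them by trigonometric polynomials and then add variables to lower the degree to one.
This is a nonlinear version of the linearization in Atiyah and Bott's proof of periodicity \cite{AB}.
To add variables without losing the Pontryagin classes, we adapt Cappell and Weinberger's geometric form of Siebenmann periodicity \cite{CW}, with the unitary symmetry studied in \cite{CWY}.
Weiss \cite{Weiss} discovered that a topological bundle can have Pontryagin classes in degrees where a vector bundle of the same rank has none, and Galatius and Randal-Williams \cite{GRW} produced such classes from group actions with cone points.
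We exploit the same phenomenon.

\section{Overview}

Section~\ref{sec:top} defines the signatures which will distinguish our fibrations.
Section~\ref{sec:diff} extracts from surgery and pseudoisotopy theory a two parameter family of diffeomorphisms.
In section~\ref{sec:models}, this family yields a circle action with nonzero signature on the product of a sphere and a vector space.
The vector space has a summand which can be enlarged at will, without changing any Lipschitz constant.
We use that summand to give the action as many constants of motion as we like; we call these \emph{parameters}.

Section~\ref{sec:sphere} changes coordinates so that each orbit projects to a great circle on the sphere, and to a trigonometric polynomial in the vector space.
Section~\ref{sec:vector} straightens the trigonometric polynomials as well.
The price is that the parameters have to outnumber the other coordinates, by a factor proportional to the degree.
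Section~\ref{sec:close} makes the result agree with a Hopf fibration at infinity.
For this we twist the action, at some frequency \(a\).
The obstruction to be cancelled then grows like \(a\), while the effect of the twist grows like \(a^2\).
Section~\ref{sec:main} puts the pieces together.

\section{Elementary topology}\label{sec:top}

Write \(S(V)\) for the unit sphere of a Euclidean space \(V\).
If \(\phi_\theta\) is an action of the circle \(\R/2\pi\Z\), a map \(f\) to a real vector space is \emph{linear on orbits} if
\[
f\circ\phi_\theta=(\cos\theta)\,f+(\sin\theta)\,f\circ\phi_{\pi/2}.
\]
If \(f\) also vanishes nowhere, then \(f/|f|\) takes each orbit once around a great circle, with nonzero velocity.
A map to a complex vector space is \emph{equivariant} if \(f\circ\phi_\theta=e^{i\theta}f\).
The equivariant functions of a free action are the sections of a line bundle \(H\) on the orbit space; let \(h=c_1(H)\).

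An oriented \emph{continuous great circle fibration} is a continuous circle action on \(S^{2n+1}=S(V)\) for which the inclusion into \(V\) is linear on orbits.
It is \emph{Lipschitz} if its velocity field is.
Small pieces of great hyperspheres are cross sections, so the base \(X\) is a topological manifold.
The classifying map of \(H\) gives a homotopy equivalence \(X\to\CP^n\).
Orient \(X\) by \(h^n\).
Topological manifolds have rational \(L\)-classes, for which the signature theorem holds \cite{KS}.
Let
\[
\sigma_\kappa(X)=\int_X L(X)\tanh^\kappa h .
\]
These numbers vanish unless \(n-\kappa\) is even, so they do not depend on the sign of \(h\), and are homeomorphism invariants of \(X\).
They carry the same information as the rational Pontryagin classes.
If \(Y\subset X\) is a closed submanifold dual to \(h^\kappa\), with a tubular neighborhood \(H^{\oplus\kappa}|_Y\), then \(\sigma_\kappa(X)=\sign Y\).

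\begin{theorem}\label{thm:class}
Two continuous great circle fibrations of \(S^{2n+1}\), \(n\ge3\), have homeomorphic bases just when their numbers \(\sigma_\kappa\) agree.
They are then identified by a homeomorphism of the sphere which is an isometry on each fiber.
\end{theorem}
\begin{proof}
By Sullivan's classification \cite[\S14C]{Wall}, \cite{KS}, the topological structure \(X\to\CP^n\) is determined by its splitting invariants along \(\CP^i\), \(0<i<n\).
For even \(i\) these are \((\sigma_{n-i}-1)/8\).
For odd \(i\) they are linear in the Kervaire classes, which are pulled back from \(H^*(G/\mathrm{Top};\Z/2)\) by the normal invariant \cite[chapter 4]{MM}.
Pull the structure back along the circle bundle \(\RP^{2n+1}\to\CP^n\).
Since \(\phi_\pi\) is the antipodal map, we get a self-equivalence of \(\RP^{2n+1}\).
It is homotopic to a linear map, so its normal invariant is trivial.
The circle bundle induces an injection in cohomology modulo 2, so the Kervaire classes vanish.
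Equality of the \(\sigma_\kappa\) therefore gives a homeomorphism of bases preserving \(h\), which lifts to the principal circle bundles.
\end{proof}

The next lemma is known \cite{KR}; we prove the case that we need.

\begin{lemma}\label{lem:fixed}
Let the circle act semifreely and locally linearly on a closed oriented topological manifold \(M\), with fixed set \(F\) of codimension \(4m\).
Orient \(F\) using the complex structure of the normal representations.
Then \(\sign M=\pm\sign F\).
\end{lemma}
\begin{proof}
In \(C=(M\times D^2)/S^1\), the complement of \(F=F\times0\) is an oriented manifold with boundary \(M\).
Near a point of \(F\), the space \(C\) is the product of a chart of \(F\) with the cone on \(\CP^{2m}\).
Let \(R\) be the direct limit of the rational cohomology of the deleted neighborhoods of \(F\).
By the Leray spectral sequence, \(R\) is free over \(H^*(F)\) on \(1,x,\dots,x^{2m}\), where \(x\) is the Euler class of the action.
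By Lefschetz duality, the image of \(H^*(C\setminus F)\) in \(H^*(M)\oplus R\) is its own annihilator.
So \(M\) and \(R\) have the same signature, up to sign.
The subspace \(\bigoplus_{i<m}x^iH^*(F)\) of \(R\) is isotropic, and its annihilator modulo itself is \(x^mH^*(F)\), with the intersection form of \(F\).
\end{proof}

\section{Diffeomorphisms of products}\label{sec:diff}

Take an odd number \(q\ge3\), and a number \(j\equiv3\pmod 4\) large compared to \(q\).
Let \(Z=\CP^q\).
Write \(\Diff_c\) for the group of compactly supported diffeomorphisms, which are allowed to move the boundary.
All groups of components in this section are abelian, because supports can be translated apart.

Suppose that \(M\) is \(S^2\), \(Z\) or \(Z\times S^2\), that \(l\ge j\), and that \(\varphi\in\Diff_c(M\times\R^l)\).
Let \(T_\varphi\) be the mapping torus of \(\varphi\) on \(M\times S^l\).
Each class \(\alpha\in H^{2i}(M;\Q)\), \(2i\le\dim M\), extends uniquely to \(T_\varphi\); let
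\[
\sigma_\varphi(\alpha)=\int_{T_\varphi}L(T_\varphi)\,\alpha .
\]
We use three standard facts.
\begin{enumerate}
\item[(a)] For these \(M\), the map \(\varphi\mapsto\sigma_\varphi\) identifies \(\pi_0\Diff_c(M\times\R^l)\otimes\Q\) with the dual of the sum of the \(H^i(M;\Q)\) with \(i>0\) and \(i\equiv\dim M+l+1\pmod4\).
\item[(b)] For \(0<4a\le 2q\), the natural map
\[
\pi_{4a}\Diff_c(S^2\times\R^j)\to\pi_0\Diff_c(S^2\times\R^{j+4a})
\]
is rationally onto, and \(\pi_{4a-1}\Diff_c(\R^{j+3})\) is a torsion group.
\item[(c)] If \(M\) is \(\RP^{2q+1}\) or \(\RP^{2q+1}\times S^2\), and \(l\ge j\), then \(\pi_0\) and \(\pi_1\) of \(\Diff_c(M\times\R^l)\) have rank at most a constant \(C_0\), independent of \(q\) and \(l\).
\end{enumerate}

Here is where they come from.
All five manifolds \(M\) have finite homotopy groups above dimension \(2q+1\).
So the space of self-equivalences of \(M\times D^l\) fixing the boundary has finite homotopy groups.
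Therefore \(\pi_i\) of the block diffeomorphism group is rationally the smooth structure group of \(M\times D^{l+i+1}\) relative to the boundary.
In the surgery exact sequence \cite{Wall}, the \(L\)-class identifies the normal invariants rationally with \(H^{4*}(M\times D^{l+i+1},\partial;\Q)\).
For simply connected \(M\), the structure group is rationally the subspace on which the signature vanishes, and pseudoisotopy implies isotopy \cite{Cerf}.
This gives (a).

The first part of (b) is the splitting of Burghelea and Lashof \cite{BL}, in Igusa's stable range \cite{Igusa}.
The second is the computation of Farrell and Hsiang \cite{FH} for disks of even dimension.

In (c), the rational cohomology of \(M\) has dimension at most 4 and the \(L\)-groups of \(\Z/2\) have rank at most 2, which bounds the ranks for block diffeomorphisms.
In these degrees, diffeomorphisms differ from block diffeomorphisms by at most two subquotients of \(\pi_0\) and \(\pi_1\) of concordance spaces \cite{Hatcher}.
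Those groups are summands of \(\pi_2\) and \(\pi_3\) of Waldhausen's \(A(M)\) \cite{Igusa,WJR}, which depend only on the 4-type of \(M\) and are finitely generated \cite{Betley}.

For \(C=S^1\) or \(C=\{\pm1\}\), acting on \(S^{2q+1}\), let \(\mathcal G^C\) be the group of \(C\)-equivariant elements of \(\Diff_c(S^{2q+1}\times\R^j\times D^3)\).
It has two subgroups: \(\mathcal F^C\), the elements which preserve the projection to \(S^{2q+1}\), and \(\mathcal D^C\), the elements of the form \(\varphi\times\mathrm{id}_{D^3}\).
Compactly supported cohomology vanishes here in degrees below \(j\).
So each of these groups is weakly equivalent to the corresponding group for the quotient manifold \(Z\) or \(\RP^{2q+1}\).
Restriction to the boundary gives a fibration sequence, for any closed \(M\):
\begin{equation}\label{eq:restrict}
\Diff_c(M\times\R^{j+3})\to\Diff_c(M\times\R^j\times D^3)\to\Diff_c(M\times\R^j\times S^2).
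\end{equation}

\begin{lemma}\label{lem:square}
For suitable \(q\) and \(j\), there is a smooth family \(\varphi_{\rho,\tau}\in\mathcal G^{\pm1}\), for \(0\le\rho,\tau\le1\), with
\[
\varphi_{\rho,0}=\mathrm{id},\qquad
\varphi_{\rho,1}\in\mathcal G^{S^1},\qquad
\varphi_{0,\tau}\in\mathcal F^{\pm1},\qquad
\varphi_{1,\tau}\in\mathcal D^{\pm1},
\]
so that the diffeomorphism \(\psi\) of \(Z\times\R^j\) induced by \(\varphi_{1,1}\) has \(\sigma_\psi\ne0\).
\end{lemma}
\begin{proof}
Let \(x\) generate \(H^2(S^2)\), and take \(1\le a\le(q-1)/2\).
By (a), (b) and \eqref{eq:restrict} with \(M\) a point, there is a based map \(S^{4a}\to\Diff_c(\R^j\times D^3)\) whose restriction to the boundary, as a diffeomorphism of \(S^2\times\R^{j+4a}\), has \(\sigma(x)\neq0\).
Extend it multiplicatively to the loop space \(\Omega S^{4a+1}\).
Compose with a map \(Z\to\Omega S^{4a+1}\) which is nonzero on \(H^{4a}\), to get \(\gamma_a\in\pi_0\mathcal F^{S^1}\).
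The image of \(\gamma_a\) in \(\pi_0\mathcal F^{\pm1}\) has finite order, since the group \([\RP^{2q+1},\Omega S^{4a+1}]\) is finite.

The mapping torus of the boundary restriction of \(\gamma_a\) is a bundle over \(Z\times S^1\), with fiber \(S^2\times S^j\), pulled back from \(\Omega S^{4a+1}\times S^1\).
Let \(L_v\) be the \(L\)-class of its vertical tangent bundle.
The fiber integral of \(L_v\) lies in degrees \(3\) modulo \(4\), so it vanishes.
The fiber integral of \(L_vx\) has as lowest term a nonzero multiple of the product of \(h^{2a}\) with the generator of \(H^1(S^1)\).
So \(\sigma_{\gamma_a}(h^i)=0\) for all \(i\), and the functionals \(h^i\mapsto\sigma_{\gamma_a}(h^ix)\), for the various \(a\), are linearly independent.
After replacing \(\gamma_a\) by a multiple, (a) realizes the functional as \(\sigma_{\psi_a}\) for some \(\psi_a\in\pi_0\mathcal D^{S^1}\).
By (a) again, \(\gamma_a\) and \(\psi_a\) agree rationally on the boundary, while \(\pi_0\Diff_c(Z\times\R^{j+3})\otimes\Q=0\).
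After taking multiples once more, \(\gamma_a\) and \(\psi_a\) are therefore joined by a path in \(\mathcal G^{S^1}\).

Let \(\mathcal P^C\) be the group of paths in \(\mathcal G^C\) from \(\mathcal F^C\) to \(\mathcal D^C\).
We have found \((q-1)/2\) elements of \(\pi_0\mathcal P^{S^1}\).
By (c), \eqref{eq:restrict} and the exact sequence
\[
\pi_1\mathcal G^{\pm1}\to\pi_0\mathcal P^{\pm1}\to\pi_0\mathcal F^{\pm1}\times\pi_0\mathcal D^{\pm1},
\]
their images in \(\pi_0\mathcal P^{\pm1}\) generate a group of rank at most \(3C_0\).
If \(q>6C_0+1\), some nontrivial integer combination of them has trivial image.
A null homotopy of that image is the required family.
\end{proof}

\section{Models}\label{sec:models}

\subsection{Definitions}
Let \(E_m\) be the space of complex \(m\times2\) matrices, with \(U(m)\) acting on the left.
Let \(E=\bigcup E_m\) and \(K=\bigcup U(m)\).
For a Hermitian space \(W\), and numbers \(t\ge1\) and \(j\) with \(t+j\equiv0\pmod4\), let
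\[
\Omega=S(W)\times\R^t\times\R^j\times E,
\]
with coordinates \((z,b,y,e)\).
We write \(\eta=(y,e)\), and write \(\tau\) for \(b\) when \(t=1\).
Let \(\Omega_m\) be the subset where \(e\in E_m\).
Any \(K\)-invariant vector field is tangent to each \(\Omega_m\).
Any two points of \(\Omega\) can be moved together into \(\Omega_4\) by \(K\), so for invariant objects, \emph{Lipschitz estimates on \(\Omega_4\) hold on all of \(\Omega\)}.

A \emph{model with \(t\) parameters} consists of the following two things.
\begin{enumerate}
\item A Lipschitz \(K\)-invariant vector field \(\nu\) on \(\Omega\), generating a free circle action \(\phi_\theta\), with \(\nu b=0\) and \(\phi_\pi(z,b,\eta)=(-z,b,\eta)\).
Outside a bounded set, \(\nu\) is the \emph{standard} field \((iz,0,0)\).
\item A \(K\)-invariant subset \(Y\) of the orbit space, the \emph{section}.
It meets each \(X_m=\Omega_m/S^1\) in a submanifold \(Y_m\) on which \(U(m)\) acts locally linearly, with an invariant tubular neighborhood \(H^{\oplus\kappa}|_{Y_m}\).
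Outside a bounded set, \(Y\) is given by \(z_1=\dots=z_\kappa=0\), and its tubular neighborhood comes from \(\CP(W)\).
\end{enumerate}
Cut \(Y_m\) off along a large sphere in the variables \((b,\eta)\), and glue it to the corresponding piece of the standard section, with orientation reversed.
Call the resulting closed manifold \(\hat Y_m\).
The \emph{signature} of the model is \(\sign\hat Y_0\).
Applying lemma~\ref{lem:fixed} to the scalars in \(U(m)\),
\begin{equation}\label{eq:periodic}
\sign\hat Y_m=\pm\sign\hat Y_0 .
\end{equation}
We will often change the speed of \(\nu\), or change coordinates by a \(K\)-equivariant bi-Lipschitz map with bounded support.
Neither operation alters the orbit spaces, the section or the signature.
After a change of coordinates we have to check that the derivatives of the new coordinates along \(\nu\) are Lipschitz.

\subsection{A first model}
Call a function \emph{tame} if it and all of its iterated derivatives along the flow are locally Lipschitz.

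\begin{lemma}\label{lem:first}
There is a model with \(W=\C^{q+1}\), one parameter and nonzero signature, in which \(z\) is tame, and which admits a Lipschitz \(K\)-invariant equivariant map \(\Omega\to S(W)\).
\end{lemma}
\begin{proof}
Take \(\varphi_{\rho,\tau}\) from lemma~\ref{lem:square}, supported over the interior of the unit disk \(D^j\).
Make it independent of each of \(\rho,\tau\) near the ends of the interval, and extend it to all real \(\rho,\tau\).

First we lift it from \(D^3\) to \(S(E)\).
Identify \(v\in\R^3\) with a traceless Hermitian \(2\times2\) matrix \(\hat v\), so that \(\hat v^2=|v|^2\).
The equation \(e^*e=\frac12(1+\hat v)\) identifies \(S(E)/K\) with \(D^3\).
Take a vector field whose \(D^3\) component \(\dot v\) is tangent to the boundary.
Then \(\langle\dot v,v\rangle=(1-|v|^2)\mu\) for a smooth function \(\mu\), and
\[
\dot e=\tfrac12\,e\,(\hat v_1-\mu),\qquad v_1=\dot v+\mu v,
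\]
is a smooth \(K\)-invariant lift, because \(\langle v_1,v\rangle=\mu\).
Lift \(\varphi_{1,\tau}\) by letting it fix \(e\), and integrate the lift of the velocity in \(\rho\).
We get \(K\)-equivariant diffeomorphisms \(\tilde\varphi_{\rho,\tau}\) of \(S(W)\times\R^j\times S(E)\), commuting with \(z\mapsto-z\).
They are the identity for \(\tau\le0\), and \(S^1\)-equivariant for \(\tau\ge1\).
They preserve \(z\) for \(\rho\le0\).

Next, take a smooth proper embedding \(\iota\) of \(D^j\times\R\) into the open half space \(\R^j\times(0,\infty)\), with bounded image, so that
\[
\iota(y',\rho)=\exp(\rho)\,(y',1)\ \text{ for }\rho\le0,\qquad
\iota(y',\rho)=(\iota_1(y'),\exp(-\rho))\ \text{ for }\rho\ge1,
\]
where \(\iota_1\) is an affine embedding whose image is far from the origin.
So one end of this tube is a cone with vertex at the origin, and the other end is a cylinder.
Where \((y,|e|)=\iota(y',\rho)\), let \(G_\tau\) fix \(\rho\) and apply \(\tilde\varphi_{\rho,\tau}\) to \((z,y',e/|e|)\).
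On the cylinder, \(G_\tau\) is a diffeomorphism in \((z,y)\) times the identity in \(e\), so it extends smoothly to \(e=0\).
Extend it by the identity to the rest of \(S(W)\times\R^j\times E\).
The result is a diffeomorphism away from \(\eta=0\).
Near \(\eta=0\), it preserves \(z\) and is homogeneous of degree one in \(\eta\).

Let \(\phi_\theta\) be the standard action conjugated by \(G_\tau\).
It is standard outside a bounded set.
Near \(\eta=0\) it is standard in \(z\), and in \(\eta\) it is homogeneous of degree one and smooth off the origin.
So all coordinates are tame.
The equivariant map is \(z\circ G_\tau^{-1}\).

The orbit space \(X_0\) is \(Z\times\R\times\R^j\), cut along a level of \(\tau\) and reglued by a copy of \(\psi\).
Pick \(\kappa\) with \(\sigma_\psi(\tanh^\kappa h)\ne0\).
The map \((z_1,\dots,z_\kappa)\) is equivariant near \(\eta=0\) and outside a bounded set.
Extend it, using an invariant cutoff function, to a \(K\)-invariant equivariant map \(\Omega\to\C^\kappa\), smooth off \(\eta=0\).
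Add a generic linear function of \(z\circ G_\tau^{-1}\), times an invariant cutoff function which is positive wherever we altered the map.
By Sard's theorem, the result is transverse to zero on every \(\Omega_m\).
Let \(Y\) be its zero set.
Near \(\eta=0\), \(X_m\) is a bundle over \(Z\times\R\) with homogeneous transition functions, and \(Y_m\) is the part above \(\CP^{q-\kappa}\times\R\).
There we build the tubular neighborhood from a homogeneous invariant connection, and we extend it over the smooth part as usual.
Finally, \(\sign\hat Y_0=\pm\sigma_\psi(\tanh^\kappa h)\).
\end{proof}

\subsection{Adding parameters}
Let \(\gamma\) be the tautological bundle on the Grassmannian \(\operatorname{Gr}\) of \(g\)-planes in \(\C^{g+p}\).
Call the pair \((g,p)\) \emph{good} if \(\int_{\operatorname{Gr}}L(\gamma)^{-2}\ne0\).

\begin{lemma}\label{lem:good}
For each \(g\ge1\), the pair \((g,p)\) is good for infinitely many \(p\).
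\end{lemma}
\begin{proof}
Write \((\tanh x/x)^2=\sum f_ix^i\).
By the Cauchy and Jacobi--Trudi identities, the integral is, up to sign, the \(g\times g\) determinant \(\det(f_{p+i-l})\).
If these determinants vanish for all large \(p\), then \(\sum f_ix^i\) is a rational function \cite[\S V.5]{Koblitz}.
But it has infinitely many poles.
\end{proof}

\begin{lemma}\label{lem:parameters}
Take a good pair \((g,p)\), and numbers \(t\ge1\) and \(N\ge4(g+p)\) with
\[
t+N=2gp+4g+1.
\]
Any model with one parameter gives a model with \(t\) parameters, with the same \(W\) and \(\kappa\), and with \(j+N\) in place of \(j\).
The signature gets multiplied by a nonzero integer, which we can make as large in absolute value as we like.
Each new orbit is either standard, or is an old orbit with the same \(z\) and with \(\eta\) replaced by an affine function of \(\eta\).
\end{lemma}
\begin{proof}
The suspension of the Thom space of \(\gamma\oplus\gamma\) is rationally a wedge of spheres.
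So the Pontryagin--Thom construction gives a closed submanifold \(B\subset\R^{t+N}\) of dimension \(2gp\), with a map \(B\to\operatorname{Gr}\) of nonzero degree, and with normal bundle \(\R\oplus\gamma\oplus\gamma\).
Since the pair is good, \(\sign B\ne0\).
We can enlarge this signature by taking disjoint translates of \(B\).

Thicken \(B\) to an open submanifold \(B^+=B\times\R\), with normal bundle \(\gamma\oplus\gamma\).
This bundle has a second embedding into the trivial bundle, through \(\C^{g+p}\oplus\C^{g+p}\subset0\times\R^N\).
The two embeddings are homotopic, because the Stiefel manifold of \(4g\)-frames in \(\R^{t+N}\) is \(2gp\)-connected.
Taking orthogonal complements, the Gauss map of \(B^+\) is homotopic to a map into the open set of planes which project onto \(\R^t\).
Gromov's directed embedding theorem \cite[chapter 4]{EM} says that if the Gauss map of an embedded open manifold is homotopic to a map into an open set of planes, then the embedding is isotopic to one whose tangent planes lie in that set.
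So we can assume that \(B^+\to\R^t\) is a submersion.

The normal bundle of \(B^+\) can now be taken inside \(0\times\R^N\).
We get coordinates \(\beta\in B\), \(\tau\), and \(e'\in\gamma_\beta\oplus\gamma_\beta\cong E_g\) on a tube around \(B\).
In them, the projection to \(\R^t\) depends only on \((\beta,\tau)\), and the projection to \(\R^N\) is affine in \(e'\).
Rescale \(\tau\) and \(e\) in the old model so that its support is small.
On the tube, fix \(\beta\) and apply the old vector field to \((z,\tau,y,(e',e))\), where \((e',e)\in E_g\oplus E\cong E\).
This makes sense by \(U(g)\)-invariance.
Off the tube, use the standard field.
Define the section in the same way.

By Novikov additivity, the new signature is that of a bundle over \(B\) with fiber the old \(\hat Y_g\) and connected structure group.
By \cite{CHS} and \eqref{eq:periodic}, it is \(\pm\sign B\) times the old signature.
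\end{proof}

\section{Straightening the projection to the sphere}\label{sec:sphere}

The idea is that a function which is linear on orbits can be prescribed at one pair of antipodal points of each orbit.
We enlarge \(W\) so that each nonstandard orbit meets a certain linear subspace in at most one such pair.
Away from that subspace, a shear corrects the error.

\begin{lemma}\label{lem:shear}
Let \(W=\C^{q+1}\oplus\C^{q+2}\), and \(\mathfrak s=\Hom_\R(\C^{q+2},\C^{q+1})\subset\End_\R W\).
There is a model with one parameter and nonzero signature, and a \(K\)-invariant map \(s\colon\Omega\to\mathfrak s\) with bounded support, even in \(z\), with \(s\) and \(\nu s\) Lipschitz, so that along each orbit the ray of \((1+s)z\) runs once around a great circle with nonzero velocity.
\end{lemma}
\begin{proof}
In this proof, \(z\) is the coordinate on \(\C^{q+1}\).
Take the model of lemma~\ref{lem:first}, and extend its action to \(\C^{q+1}\times\R\times\R^j\times E\) so as to commute with positive rescaling of \((z,\eta)\).
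The extension is standard outside an invariant cone \(\Gamma=\{|\eta|\le R|z|,\ |\tau|\le R\}\), and \(z\) is still tame.
Cutting off the equivariant map, we get a tame \(K\)-invariant equivariant map \(f\) to \(\C^{q+2}\), homogeneous of degree one, with \(|f|=|z|\) near \(\Gamma\), and vanishing outside a larger cone.

Add a variable \(w\in\C^{q+2}\), on which the circle acts by scalars, and let
\[
w'=w+\bar f,\qquad
\omega=-\sum w_if_i=|f|^2-\sum w_i'f_i .
\]
Then \((z,w',\tau,\eta)\) are coordinates, \(w'\) is linear on orbits, and \(\omega\circ\phi_\theta=e^{2i\theta}\omega\).
Our new model is the action on the rays in \((z,w',\eta)\) with \((z,w')\ne0\), which we normalize by \(|(z,w')|=1\).
The old model is the locus \(w=0\), with tubular neighborhood \(H^{\oplus(q+2)}\) in the orbit space.
So the old section serves as the new one, with \(\kappa\) increased by \(q+2\), and with the same signature.

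Let
\[
\delta=z-\frac1\pi\int_0^{2\pi}(\cos\theta)\,z\circ\phi_\theta\,d\theta .
\]
Then \(z-\delta\) is linear on orbits, \(\delta\) vanishes outside \(\Gamma\), and \(\delta\circ\phi_\pi=-\delta\).
Let \(\chi\) be a smooth function of \(2|\omega|/(|w|^2+|f|^2)\), equal to \(0\) on \([0,1/2]\) and to \(1\) near \(1\).
It is constant on orbits, and within \(\Gamma\) its support has \(|w|\), \(|z|\) and \(|\omega|^{1/2}\) all comparable.
Write \(\omega=|\omega|e^{2i\alpha}\) there, and let
\[
z^\sharp=z-\delta+\chi\,(\cos\alpha)\,\delta\circ\phi_{-\alpha}.
\]
The last term is unchanged by adding \(\pi\) to \(\alpha\), and we extend it by zero.
The function \(z^\sharp\) is tame and homogeneous of degree one.
It is linear on orbits, since the flow translates \(\alpha\).

We claim that \(z^\sharp-z=sw'\) for a tame even \(s\), homogeneous of degree zero and supported in \(\Gamma\).
Where \(w'\ne0\), take \(sv=(z^\sharp-z)\langle w',v\rangle/|w'|^2\), using the real inner product.
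Near the locus \(w'=0\) in \(\Gamma\), we have \(\chi=1\), and we can take \(\alpha\) small.
There
\[
z^\sharp-z=\int_0^\alpha\frac{d}{d\theta}\bigl((\cos\theta)\,\delta\circ\phi_{-\theta}\bigr)\,d\theta
\]
is a tame multiple of \(\alpha\), and hence of \(|\omega|\sin2\alpha=-\Im\sum w'_if_i\).
This defines \(s\) near that locus.
Patch the two choices with a cutoff function of \(|w'|^2/|(z,w')|^2\).

So \((1+s)(z,w')=(z^\sharp,w')\) is linear on orbits and vanishes nowhere.
\end{proof}

\begin{lemma}\label{lem:straight}
There is a number \(d\), and a model with \(W=\C^{2q+3}\), one parameter and nonzero signature, in which \(z\) is linear on orbits and \(\eta\circ\phi_\theta\) is a trigonometric polynomial of degree at most \(d\) in \(2\theta\).
\end{lemma}
\begin{proof}
Apply lemma~\ref{lem:parameters} to the last model, with \(t=\dim\mathfrak s+1\), \(g=3\) and \(p\) large.
Call the parameters \((b,\tau)\in\mathfrak s\times\R\).
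The function \(s\) carries over, since it is \(K\)-invariant with bounded support.
Stretch the variable \(b\) until \(s\) has Lipschitz constant less than \(1/2\) in \(b\).
We can then replace the coordinate \(b\) by \(b'=b+s\).
The product of any two elements of \(\mathfrak s\) is zero, so
\[
(1+b')z=(1+b)(1+s)z .
\]
Since \(b\) is constant on orbits, the ray of this vector runs around a great circle.

Take a smooth function \(\chi\) of \(|(b',\tau,\eta)|\), with bounded support, equal to \(1\) on a ball outside which the flow is standard and \(s=0\).
Replace \(z\) by the unit vector in the direction of \((1+\chi b')z\); this is a smooth change of coordinates.
Outside the ball, \(\chi b'\) is constant on orbits.
So now \(z\) runs once around a great circle along every orbit.
Divide \(\nu\) by the positive Lipschitz function \(|\nu z|\), so that \(z\) is linear on orbits.
Count \(b'\) among the variables \(y\).

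Let \(\eta_d=\int F_d(\theta)\,\eta\circ\phi_\theta\,d\theta\), where \(F_d\) is the Fej\'er kernel of degree \(2d\), with total mass one.
Only even frequencies occur, since \(\eta\circ\phi_\pi=\eta\).
Since \(\nu\) is Lipschitz, \(\eta\circ\phi_\theta-\eta\) has Lipschitz constant \(O(|\theta|)\).
So the Lipschitz constant of \(\eta_d-\eta\) tends to zero as \(d\to\infty\).
Moreover \(\eta_d\) is \(K\)-equivariant, equals \(\eta\) outside a bounded set, and has \(\nu\eta_d\) Lipschitz.
For large \(d\), replace \(\eta\) by \(\eta_d\).
\end{proof}

From here on, this model is fixed, and with it \(W\), \(j\), \(\kappa\) and \(d\).
Let \(\ell=\dim_\R W\).

\section{Straightening the remaining coordinates}\label{sec:vector}

\begin{lemma}\label{lem:Clifford}
Take \(d'\ge1\), and let \(r=\ell2^\ell d'\).
There is a real linear map \(\Lambda\colon W\to\End\R^r\), with \(\Lambda(z)\) invertible for \(z\ne0\), which has the following property.
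For every real 2-plane \(P\subset W\), every trigonometric polynomial of degree at most \(d'\) in twice the arc length on \(S(P)\) is the last coordinate of \(\Lambda(z)^{-1}u(z)\), for some linear \(u\colon P\to\R^r\).
\end{lemma}
\begin{proof}
Let \(\Delta\supset W\) be the Clifford algebra of \(W\), so that multiplication by any unit vector of \(W\) is an isometry.
Write \(z=\sum z^i\varepsilon_i\) in a real orthonormal basis.
Write points of \(\R^r\) as arrays \(x_{il}\in\Delta\), for \(1\le i\le\ell\) and \(0\le l<d'\).
Let \(\xi_{il}=\langle x_{il},1\rangle\) and \(\xi_{id'}=0\).
Define \(u=\Lambda(z)x\) by
\[
u_{il}=z\,x_{il}-\xi_{i,l+1}z^i\varepsilon_i .
\]
This is triangular in \(l\), so invertible.
For \(|z|=1\) we have \(\langle u_{il},z\rangle=\xi_{il}-(z^i)^2\xi_{i,l+1}\), and so
\[
\sum_i\xi_{i0}=\sum_{i,l}(z^i)^{2l}\langle u_{il},z\rangle .
\]
Choose linear coordinates in which the left hand side is the last coordinate of \(x\).
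If \(u_{il}\) is linear on \(P\), then \(\langle u_{il},z\rangle\) is an arbitrary trigonometric polynomial of degree at most one in twice the arc length.
Some \((z^i)^2\) has degree exactly one.
Repeated division by it gives the result.
\end{proof}

Let \(U\) be a real vector space.
Following \cite{McKay}, a subspace of \(\Hom_\R(P,U)\) is \emph{elliptic} if evaluation at each nonzero vector of the plane \(P\) maps it isomorphically to \(U\).
An \emph{elliptic bundle} is a smooth choice of elliptic subspace \(\mathcal E_P\) for each complex line \(P\in\CP(W)\).
The graphs of the elements of \(\mathcal E\), over the circles \(S(P)\), fiber \(S(W)\times U\).

\begin{lemma}\label{lem:Phi}
Take a circle action on \(S(W)\times\R^{(r-1)k}\times\R^k\), with coordinates \((z,b,\eta)\), and with locally Lipschitz velocity.
Suppose that \(z\) is linear on orbits, that \(b\) is constant on orbits, and that \(\eta\circ\phi_\theta\) has degree at most \(d'\) in \(2\theta\).
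Suppose that outside a compact set the velocity is \((iz,0,A(\C z)\eta)\), for a smooth map \(A\colon\CP(W)\to\mathfrak{so}(k)\).
Let \(U=\R^{rk}\).

Then there is a locally bi-Lipschitz homeomorphism \(\Phi\) onto \(S(W)\times U\) which preserves \(z\) and is linear on orbits.
Outside a compact set, it takes orbits to the graphs of the elements of an elliptic bundle \(\mathcal E(A)\).
This bundle depends only on \(A\), respects direct sums, and is isomorphic to the quotient of \(S(W)\times\R^{rk}\) by the flow of \((iz,0,A\eta)\).
\end{lemma}
\begin{proof}
In lemma~\ref{lem:Clifford}, choose \(u\) to depend linearly on the trigonometric polynomial and smoothly on \(P\), by splitting a surjection of vector bundles.
Apply this choice to each of the \(k\) components of \(\eta\) along each orbit.
Writing \(\Lambda\) also for the sum of \(k\) copies of \(\Lambda\), we get a function \(T\) valued in \(\R^{(r-1)k}\) so that \(\Lambda(z)(T,\eta)\) is linear on orbits.
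The function \(T\) is smooth in \((z,\nu z)\) and linear in the Fourier coefficients of \(\eta\), so it is locally Lipschitz.
Outside a compact set it is independent of \(b\) and linear in \(\eta\).
So for small \(\epsilon>0\), the function \(\epsilon T\) has Lipschitz constant less than \(1/2\) in \(b\).
Let
\[
\Phi(z,b,\eta)=\bigl(z,\ \Lambda(z)(b+\epsilon T,\epsilon\eta)\bigr).
\]
This is a locally bi-Lipschitz homeomorphism.
It is linear on orbits, since \(\Lambda(z)(b,0)\) is.
Outside a compact set it agrees with an isomorphism of vector bundles over \(S(W)\), which takes the orbits of \((iz,0,A\eta)\) to an elliptic bundle.
Rescaling \(\eta\) shows that this bundle is independent of \(\epsilon\).
\end{proof}

\section{Closing up}\label{sec:close}

An elliptic bundle is \emph{inessential} if it is homotopic through elliptic bundles to \(P\mapsto\Hom_\C(P,U)\), for some constant complex structure on \(U\).

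\begin{lemma}\label{lem:cap}
Take an inessential elliptic bundle \(\mathcal E\), and a compact subset of \(S(W)\times U\).
There is a smooth fibration of \(S(W)\times U\), by graphs of linear maps over the circles \(S(P)\), \(P\in\CP(W)\), which agrees with that of \(\mathcal E\) on the compact set, and with that of a constant complex structure near infinity.
\end{lemma}
\begin{proof}
Take a smooth homotopy \(\mathcal E_\rho\), with isomorphisms \(I_\rho\colon\mathcal E\to\mathcal E_\rho\) and \(I_0=\mathrm{id}\), constant for \(\rho\le1\) and for \(\rho\ge2\).
Use the graphs of \(I_{\epsilon\log|v|}v\), for \(v\in\mathcal E\).
For fixed \(z\in S(P)\), the derivative of \(v\mapsto(I_{\epsilon\log|v|}v)(z)\) is within \(O(\epsilon)\) of a compact family of isomorphisms \(\mathcal E_P\to U\).
For small \(\epsilon\), this map is a proper local diffeomorphism, so a diffeomorphism.
\end{proof}

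\begin{lemma}\label{lem:balance}
There are numbers \(d'\ge d\), \(m_0\) and \(k_0\ge8m_0\), and a smooth map \(A_0\colon\Gro(W)\to\mathfrak u(m_0)\) on the Grassmannian of oriented real 2-planes, with the following properties.
The eigenvalues of \(A_0\) lie in \(2i\Z\), and have absolute value at most \(2(d'-d)\).
If \(A_0\) acts on \(\R^{k_0}=\R^{k_0-4m_0}\oplus E_{m_0}\) through the second summand, then \(\mathcal E(A_0)\) is inessential.
\end{lemma}
\begin{proof}
Write \(\ph\) for the Chern character of the complexification of a real bundle on \(\CP(W)=\CP^{2q+2}\).
For each even number \(c>0\), we have two kinds of blocks.
The first is the constant \(ic\in\mathfrak u(1)\), for which the quotient bundle is \(H^{c}\).
For the second, take an oriented orthonormal basis \(v_1,v_2\) of the plane.
Raise each coordinate of \(v_1-iv_2\in\C^\ell\) to the power \(c\), and let \(\Pi\) be the orthogonal projection onto the line through the resulting vector.
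This \(\Pi\) depends only on the oriented plane.
The block is \(ic\Pi\in\mathfrak u(\ell)\).
The vector that we used is a section invariant under the flow, so the quotient bundle is \(\C\oplus\ker\Pi\), which has the stable class of \(-H^{-c}\).
The space \(E_m\) is two copies of \(\C^m\).
So the two kinds of block add \(\pm4(\cosh ch-1)\) to \(\ph\mathcal E(A)\).

Take a large even number \(a\).
Let \(d'=d+(q+1)a/2\), so that \(r=O(a)\).
The equation
\[
\sum_{l=1}^{q+1}x_l\,(\cosh lah-1)=\cosh h-1\pmod{h^{2q+3}}
\]
is the Vandermonde system \(\sum_l l^{2i}x_l=a^{-2i}\), \(1\le i\le q+1\).
Its solution is rational, with \(x_l=O(a^{-2})\).
Pick \(k_0\) so that the numbers \(n_l=rk_0x_l/4\) are integers.
Let \(A_0\) have \(|n_l|\) blocks with \(c=la\), of the kind given by the sign of \(n_l\).
Then
\[
m_0\le\ell\sum|n_l|=k_0\,O(1/a),
\]
so \(k_0\ge8m_0\) if \(a\) is large.
By construction, \(\ph\mathcal E(A_0)=rk_0\cosh h\).

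An elliptic subspace is the graph of a linear transformation without real eigenvalues, and these deformation retract to the complex structures \cite{McKay}, \cite[proposition 2]{CGN}.
So \(\mathcal E(A_0)\) is homotopic to \(P\mapsto\Hom_\C(P,(U,J_P))\), for some family \(J_P\) of complex structures on \(U\).
The complex bundle \((U,J_P)\) is trivial as a real bundle, so its Chern character is \(rk_0/2+o\), where \(o\) is an odd polynomial in \(h\).
Therefore
\[
\ph\mathcal E(A_0)=rk_0\cosh h+2\,o\sinh h .
\]
So \(oh=0\), and since \(2q+2\) is even, \(o=0\).
The stable space \(SO/U\) of complex structures is an \(H\)-space under direct sum, and the odd components of the Chern character generate its rational cohomology.
So the class of \(J_P\) has finite order.
Replace \(A_0\), \(m_0\) and \(k_0\) by the sum of a suitable number of copies.
\end{proof}

\section{The fibrations}\label{sec:main}

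\begin{theorem}\label{thm:main}
For every sufficiently large \(n\), the sphere \(S^{2n+1}\) has infinitely many Lipschitz great circle fibrations, no two of whose bases are homeomorphic to each other, and none of whose bases is homeomorphic to \(\CP^n\).
Each of these fibrations is smooth on a dense open set.
\end{theorem}
\begin{proof}
Fix \(d',r,m_0,k_0,A_0\) as in lemma~\ref{lem:balance}.
Let \(g=4r\), and take a large \(p\) for which \((g,p)\) is good.
Let \(k\) be the largest multiple of \(k_0\) for which
\[
N=2gp+4g+1-(r-1)k
\]
is at least \(4(g+p)\).
As \(p\to\infty\),
\[
N=4p+O(1),\qquad k=\frac{8r-4}{r-1}\,p+O(1),
\]
so \(N+j\le k/2\) for large \(p\).
Since \(r\) and \(j+1\) are multiples of \(4\), we can write \(k=N+j+4m\).
The sum \(A\) of \(k/k_0\) copies of \(A_0\) fits inside \(\mathfrak u(m)\), because \(4m\ge k/2\).

Apply lemma~\ref{lem:parameters} to the model of lemma~\ref{lem:straight}, with \(t=(r-1)k\).
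We get actions on
\[
\Omega_m=S(W)\times\R^{(r-1)k}\times\R^k,
\]
with arbitrarily large signature, in which \(z\) is linear on orbits and \(\eta\) has degree at most \(d\).
Let \(P\in\Gro(W)\) be the plane spanned by \(z\) and \(\nu z\).
It is Lipschitz, and invariant under both the flow and \(U(m)\).
So the vector field \(\dot e=A(P)e\) commutes with \(\nu\), and their sum generates the \emph{twisted} action
\[
\exp(\theta A(P))\circ\phi_\theta .
\]
In it, \(\eta\) has degree at most \(d'\), so lemma~\ref{lem:Phi} applies.
The bundle \(\mathcal E(A)\) is inessential, so we can use lemma~\ref{lem:cap} to alter the resulting fibration of \(S(W)\times U\) outside a large compact set.
Project radially to \(S(W\oplus U)\).
We obtain a great circle fibration of the complement of \(S(U)\), with locally Lipschitz unit tangent field, equal to a Hopf fibration near \(S(U)\).
It extends to a Lipschitz great circle fibration of \(S(W\oplus U)\).
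Let \(X\) be its base.

We compute \(\sigma_\kappa(X)\).
Let the circle act on the product of \(U(m)\) with the manifold of orthonormal 2-frames of \(W\), by \(\exp(\theta A)\) and by rotation.
The quotient is a principal \(U(m)\)-bundle \(\mathcal Q\to\Gro(W)\).
The orbit space of the twisted action is the fiber product \((\mathcal Q\times_{\Gro(W)}X_m)/U(m)\).
It contains the submanifold
\[
Y'=(\mathcal Q\times_{\Gro(W)}Y_m)/U(m).
\]
By homotopy invariance, the pullback of \(\mathcal Q\) to the invariant tubular neighborhood of \(Y_m\) is equivariantly a pullback from \(Y_m\).
So \(Y'\) again has a tubular neighborhood \(H^{\oplus\kappa}\).
The scalars in \(U(m)\) act on \(Y'\), locally just as on \(Y_m\), with fixed set \(Y_0\).

Outside a compact set, \(Y'\) is given by \(z_1=\dots=z_\kappa=0\).
These equations extend it to a closed submanifold \(\bar Y\subset X\), with tubular neighborhood \(H^{\oplus\kappa}\).
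A generic linear \(\CP^\kappa\) near \(\CP(U)\) meets \(\bar Y\) transversely in one point, so \(\bar Y\) is dual to \(h^\kappa\).
If we carry out the same construction on the standard model, we get a fibration which deforms smoothly to the Hopf fibration, by sliding the homotopy in lemma~\ref{lem:cap}.
So by Novikov additivity and lemma~\ref{lem:fixed},
\[
\sigma_\kappa(X)-\sigma_\kappa\bigl(\CP(W\oplus U)\bigr)=\pm\sign\hat Y_0 .
\]
The right hand side is arbitrarily large in absolute value, while \(W\) and \(U\) are fixed.
This gives infinitely many homeomorphism types, for one value of \(n\).
Every vector field and change of coordinates that we used is smooth where \(e\ne0\), so the fibrations are smooth on a dense open set.

To pass from \(n\) to \(n+1\), extend the action from \(S(V)\) homogeneously to \(V\), and take the product with the scalar action on \(\C\).
This is the sum of twisted complex structures of \cite{McKay}.
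It gives a Lipschitz great circle fibration of \(S(V\oplus\C)\), smooth on a dense open set.
The new base \(X'\) contains \(X\) as a submanifold dual to \(h\), with tubular neighborhood \(H\).
So \(\sigma_{\kappa+1}(X')=\sigma_\kappa(X)\).
\end{proof}

\begin{corollary}
For every sufficiently large \(n\), the space of continuous great circle fibrations of \(S^{2n+1}\) has infinitely many path components in the uniform topology.
\end{corollary}
\begin{proof}
A path of fibrations is a free circle action on \(S^{2n+1}\times[0,1]\).
Its orbit space is a topological cobordism over which \(h\) extends, so each \(\sigma_\kappa\) is the same at both ends.
\end{proof}

For \(S^3\) there are two components \cite{GW}.

\section{Further remarks}

Our fibrations fail to be smooth only because we took cones: once in lemma~\ref{lem:first}, once in lemma~\ref{lem:shear}, and again to raise \(n\).
The base of a \(C^1\) great circle fibration is an elliptic submanifold of the Grassmannian, and ellipticity is an open condition \cite{McKay}.
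So such a fibration can be approximated by smooth ones with the same base.
Improving ``Lipschitz'' to ``\(C^1\)'' in theorem~\ref{thm:main} would therefore disprove Sato's assertion for smooth fibrations.
If instead that assertion is true, then its proof has to use some property of smooth fibrations which Lipschitz fibrations lack.

\begin{thebibliography}{99}

\bibitem{AB}
M.~Atiyah and R.~Bott, \emph{On the periodicity theorem for complex vector bundles}, Acta Math. \textbf{112} (1964), 229--247.

\bibitem{Betley}
S.~Betley, \emph{On the homotopy groups of \(A(X)\)}, Proc. Amer. Math. Soc. \textbf{98} (1986), 495--498.

\bibitem{BL}
D.~Burghelea and R.~Lashof, \emph{Geometric transfer and the homotopy type of the automorphism groups of a manifold}, Trans. Amer. Math. Soc. \textbf{269} (1982), 1--38.

\bibitem{CGN}
P.~Cahn, H.~Gluck, and H.~Nuchi, \emph{Deformation and extension of fibrations of spheres by great circles}, arXiv:1502.03428.

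\bibitem{CW}
S.~Cappell and S.~Weinberger, \emph{A geometric interpretation of Siebenmann's periodicity phenomenon}, Geometry and topology (Athens, Ga., 1985), Dekker, New York, 1987, pp.~47--52.

\bibitem{CWY}
S.~Cappell, S.~Weinberger, and M.~Yan, \emph{Topological classification of multiaxial \(U(n)\)-actions}, J. Eur. Math. Soc. \textbf{17} (2015), 2175--2208.

\bibitem{Cerf}
J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

\bibitem{CHS}
S.~S. Chern, F.~Hirzebruch, and J.-P. Serre, \emph{On the index of a fibered manifold}, Proc. Amer. Math. Soc. \textbf{8} (1957), 587--596.

\bibitem{EM}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the \(h\)-principle}, Amer. Math. Soc., 2002.

\bibitem{FH}
F.~T. Farrell and W.~C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. \textbf{32}, part 1, Amer. Math. Soc., 1978, pp.~325--337.

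\bibitem{GRW}
S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. \textbf{802} (2023), 287--305.

\bibitem{GW}
H.~Gluck and F.~W. Warner, \emph{Great circle fibrations of the three-sphere}, Duke Math. J. \textbf{50} (1983), 107--132.

\bibitem{Hatcher}
A.~Hatcher, \emph{Concordance spaces, higher simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. \textbf{32}, part 1, Amer. Math. Soc., 1978, pp.~3--21.

\bibitem{Igusa}
K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, \(K\)-Theory \textbf{2} (1988), 1--355.

\bibitem{KR}
K.~Kawakubo and F.~Raymond, \emph{The index of manifolds with toral actions and geometric interpretations of the \(\sigma(\infty,(S^1,M^n))\) invariant of Atiyah and Singer}, Invent. Math. \textbf{15} (1972), 53--66.

\bibitem{KS}
R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton Univ. Press, 1977.

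\bibitem{Koblitz}
N.~Koblitz, \emph{\(p\)-adic numbers, \(p\)-adic analysis, and zeta-functions}, second ed., Springer-Verlag, 1984.

\bibitem{MM}
I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Princeton Univ. Press, 1979.

\bibitem{McKay}
B.~McKay, \emph{The Blaschke conjecture and great circle fibrations of spheres}, arXiv:math/0112027, revised version.

\bibitem{McKaySurvey}
B.~McKay, \emph{Summary of progress on the Blaschke conjecture}, arXiv:1309.1326, revised version.

\bibitem{Sato}
H.~Sato, \emph{On topological Blaschke conjecture. I. Cohomological complex projective spaces}, Geometry of geodesics and related topics (Tokyo, 1982), North-Holland, 1984, pp.~231--238.

\bibitem{Song}
K.~Song, \emph{Blaschke conjecture and complex geometry}, arXiv:2609.23822.

\bibitem{WJR}
F.~Waldhausen, B.~Jahren, and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Princeton Univ. Press, 2013.

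\bibitem{Wall}
C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second ed., Amer. Math. Soc., 1999.

\bibitem{Weiss}
M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. \textbf{25} (2021), 3351--3424.

\bibitem{Yang}
C.~T. Yang, \emph{Smooth great circle fibrations and an application to the topological Blaschke conjecture}, Trans. Amer. Math. Soc. \textbf{320} (1990), 507--524.

\end{thebibliography}

\end{document}
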